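\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[twoside,left=3.4cm,right=3.4cm,bottom=3cm,top=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thmperiods}{Theorem \ref{thm:periods}}
\newtheorem*{thmhodge}{Theorem \ref{thm:hodge}}

\title[Calabi--Yau hypersurfaces with the same periods]{Non-birational Calabi--Yau hypersurfaces with the same periods}
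\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A K3 surface is determined by the periods of its holomorphic 2-form. We show that the corresponding statement is false for smooth Calabi--Yau hypersurfaces in $\PP^{n+1}$ for every $n\ge 3$: infinitely many pairwise non-birational hypersurfaces can have the same periods, with the identification given by parallel transport. We also construct arbitrarily many quintic 3-folds which have isomorphic integral Hodge structures, and isomorphic polarised Hodge structures over $\ZZ_{(p)}$ for every prime $p$, but which are neither birational nor derived equivalent. We do not decide whether the polarised Hodge structure over $\ZZ$ determines every smooth quintic.
\end{abstract}

\maketitle

\section{Introduction}
Fix $n\ge 3$ and put $d=n+2$. Let $B$ be the space of binary forms $f=\prod_{i=1}^{d}(x_1-a_ix_0)$ whose roots $a_i$ are distinct and non-zero. For $f\in B$, consider
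\[
X_f=\{f(x_0,x_1)+x_0x_2^{d-1}+x_1x_3^{d-1}+x_4^d+\dots+x_{d-1}^d=0\}\subset\PP^{n+1}.
\]
This is a smooth, simply connected Calabi--Yau $n$-fold of Picard number 1. For $n=3$ it is a quintic 3-fold.

We say that two Calabi--Yau $n$-folds $X$ and $X'$ \emph{have the same periods} if parallel transport along some path, in some smooth projective family containing both, gives an isometry $H^n(X,\ZZ)\to H^n(X',\ZZ)$ taking $H^{n,0}(X)$ to $H^{n,0}(X')$. Equivalently, suitably scaled holomorphic $n$-forms on $X$ and $X'$ have equal integrals over all corresponding cycles. K3 surfaces with the same periods are isomorphic \cite{PS}. In higher dimensions this fails completely along the family $X_f$.

\begin{thmperiods}
For every $f\in B$, the set of $f'\in B$ such that $X_{f'}$ and $X_f$ have the same periods is dense in $B$ in the analytic topology. Among these $X_{f'}$ there are infinitely many which are pairwise non-birational.
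\end{thmperiods}

Our second result concerns the whole Hodge structure. Fix a smooth plane quintic $g(x_2,x_3,x_4)=0$. For a binary quintic $f$ without multiple roots, we get a smooth quintic 3-fold
\[
Y_f=\{f(x_0,x_1)=g(x_2,x_3,x_4)\}\subset\PP^4.
\]

\begin{thmhodge}
For every $N$ there are quintics $Y_1,\dots,Y_N$ of this form, no two of which are birational or derived equivalent, such that for all $i,j$ the following hold.
\begin{enumerate}
\item For every $m\ge1$ there is an isomorphism of Hodge structures $H^3(Y_i,\ZZ)\cong H^3(Y_j,\ZZ)$ which preserves the intersection form modulo $m$.
\item For every prime $p$ there is an isomorphism of polarised Hodge structures $H^3(Y_i,\ZZ_{(p)})\cong H^3(Y_j,\ZZ_{(p)})$.
\item The quintics $Y_i$ and $Y_j$ have the same periods.
\end{enumerate}
\end{thmhodge}

In particular, one complex torus can be the intermediate Jacobian of arbitrarily many non-birational smooth quintics.

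\subsection{Torelli statements}
Following Ottem and Rennemo \cite{OR}, we call two Calabi--Yau 3-folds \emph{Hodge equivalent} if their third integral cohomology groups are isomorphic as polarised Hodge structures. Szendr\H{o}i found Hodge equivalent members of one deformation family which are birational but not isomorphic \cite{Sz00}. Ottem--Rennemo, and independently Borisov--C\u{a}ld\u{a}raru--Perry \cite{BCP}, found such pairs which are not birational, among intersections of two Grassmannians in $\PP^9$. With Verbitsky's Torelli theorem for hyper-K\"ahler varieties \cite{Ver} in mind, \cite{OR} raises the possibility of a Torelli theorem for isometries induced by parallel transport.

Both of these examples are explained by derived equivalences, and both involve the general member of the family. The quintic has neither defect. Voisin proved that a general quintic is Hodge equivalent to no other quintic \cite{Voi99}, and Ouchi deduced that derived equivalent quintics are always isomorphic \cite{Ou}. The periods of the 3-form also determine a very general quintic. Indeed, by Bryant--Griffiths \cite{BG} the line $H^{3,0}$ and its first derivatives in moduli recover the Hodge filtration, so this follows from Voisin's theorem by a countability argument.

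The question is therefore whether these generic statements hold for all smooth quintics.

\subsection{Periods, Hodge structures and polarisations}
There are three natural hypotheses for a global Torelli theorem for quintics $Y$ and $Y'$:
\begin{enumerate}
\item[(a)] $Y$ and $Y'$ have the same periods;
\item[(b)] $H^3(Y,\ZZ)\cong H^3(Y',\ZZ)$ as Hodge structures;
\item[(c)] $Y$ and $Y'$ are Hodge equivalent.
\end{enumerate}
By Theorem \ref{thm:periods}, condition (a) does not determine a quintic even up to finitely many birational classes. By Theorem \ref{thm:hodge}, conditions (a) and (b) together leave an unbounded ambiguity, and this persists if we also impose (c) at each prime separately.

We have not been able to settle the case of (c) itself, which is posed as a problem in the introduction of \cite{Ou}. The quintics that we construct for Theorem \ref{thm:hodge} are not Hodge equivalent. They show that a proof of global Torelli under (c) would have to use the polarisation over $\ZZ$ itself, since no collection of local or congruence conditions on it is enough.

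\subsection{Other work}
Theorem \ref{thm:periods} rests on the theory of Deligne and Mostow \cite{DM,Mos}. Calabi--Yau varieties whose periods are Lauricella functions appear in work of Viehweg--Zuo \cite{VZ} and Sheng--Xu--Zuo \cite{SXZ}. Lam and Tripathy used such families to disprove the algebraicity of attractor points in high dimensions \cite{LT}. Density of the monodromy of eigenspaces of cyclic covers was studied by Carlson and Toledo \cite{CT}.

The decomposition of $H^3(Y_f)$ that we use is of the kind introduced by Shioda and Katsura \cite{SK}, and the resulting ball of quintics is due to Viehweg and Zuo \cite{VZ}. For curves it is classical that the unpolarised Jacobian does not determine the curve; see Howe \cite{How} and the references there. Hodge equivalence of Calabi--Yau 3-folds after inverting a prime was considered by Szendr\H{o}i \cite{Sz04}, for 3-folds with fundamental group $\ZZ/5\ZZ$.

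\section{Some observations on $X_f$}
We use Griffiths' description of the cohomology of a smooth hypersurface $\{F=0\}\subset\PP^{n+1}$ of degree $e$, see \cite[Ch.~6]{Voi03}. Let $R$ be the Jacobian ring of $F$. Taking residues identifies $R_{(q+1)e-n-2}$ with the primitive part of $H^{n-q,q}$. This identification is equivariant for linear maps preserving $F$, after twisting by the determinant. The derivative of the period map in the direction $\dot F$ is multiplication by $\dot F$, up to non-zero constants.

\begin{lemma}\label{lem:smooth}
The variety $X_f$ is smooth. If $X_f$ and $X_{f'}$ are birational, they are projectively equivalent.
\end{lemma}
\begin{proof}
Write $\partial_i=\partial/\partial x_i$. The Jacobian ideal is generated by
\begin{equation}\label{eqn:jacobian}
\partial_0f+x_2^{d-1},\quad \partial_1f+x_3^{d-1},\quad x_0x_2^{d-2},\quad x_1x_3^{d-2},\quad x_j^{d-1}\ \ (j\ge4).
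\end{equation}
At a common zero we have $x_0\partial_0f=x_1\partial_1f=0$. Since $x_0x_1f$ has no repeated factor, this forces $x_0=x_1=0$, and then all coordinates vanish.

A birational map between smooth projective varieties with trivial canonical bundle is an isomorphism in codimension 1. Here both Picard groups are generated by the hyperplane class, so the map identifies the two systems of hyperplane sections, and is therefore linear.
\end{proof}

The group $G=\mu_{d-1}^2\times\mu_d^{d-4}$ acts on every $X_f$ by scaling $x_2,\dots,x_{d-1}$. It acts on $H^{n,0}(X_f)$ by the determinant character, which is non-trivial. Let $\HH$ be the local system on $B$ whose fibre $\HH_f$ is the eigenspace of this character in $H^n(X_f,\CC)$.

\begin{lemma}\label{lem:eigenspace}
We have $\HH_f=\HH_f^{n,0}\oplus\HH_f^{n-1,1}$, with summands of dimension $1$ and $d-1$. The derivative of the period map
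\[
\theta\colon T_fB\to\Hom(\HH_f^{n,0},\HH_f^{n-1,1})
\]
is surjective.
\end{lemma}
\begin{proof}
We have $\HH_f^{n-q,q}=R^G_{qd}$. The ring of $G$-invariant polynomials is generated by $x_0$, $x_1$, $x_2^{d-1}$, $x_3^{d-1}$ and the $x_j^d$ with $j\ge4$. Taking invariants in \eqref{eqn:jacobian} gives
\[
R^G=\CC[x_0,x_1]/(x_0\partial_0f,\;x_1\partial_1f).
\]
This is a complete intersection of two forms of degree $d$. It has dimension $d-1$ in degree $d$, and it vanishes in degrees above $2d-2$. This proves the first claim.

The space $T_fB$ consists of the forms of degree $d$ divisible by $x_0$. Together with $f$, which is zero in $R^G$, these span all binary forms of degree $d$. Hence $T_fB\to R_d^G$ is surjective.
\end{proof}

By the Hodge--Riemann relations, $\HH$ carries a flat Hermitian form of signature $(1,d-1)$ which is positive on $\HH^{n,0}$. Let $\BB$ be the ball of positive lines in a reference fibre, and let $\widetilde B$ be the universal cover of $B$. By Lemma \ref{lem:eigenspace}, the line $H^{n,0}$ defines a holomorphic submersion
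\[
P\colon\widetilde B\to\BB.
\]
It is equivariant for the monodromy representation, whose image in $\PU(1,d-1)$ we denote by $\Gamma$.

\begin{lemma}\label{lem:irreducible}
The local systems $\HH$ and $\mathfrak{sl}(\HH)$ are irreducible.
\end{lemma}
\begin{proof}
Each is a direct summand, compatibly with the Hodge decomposition, of the complexification of a polarised integral variation of Hodge structure on the quasi-projective variety $B$. So both are semisimple \cite[Thm.~4.2.6]{Del}, and it suffices to show that their flat endomorphisms are scalars.

By the theorem of the fixed part \cite[Thm.~7.22]{Sch}, the Hodge components of a flat endomorphism are flat. A flat endomorphism of pure type commutes with each component of the Gauss--Manin connection, and in particular with $\theta$ and its adjoint. By Lemma \ref{lem:eigenspace}, the values of these two operators at $f$ fill out $\Hom(\HH_f^{n,0},\HH_f^{n-1,1})$ and $\Hom(\HH_f^{n-1,1},\HH_f^{n,0})$. These subspaces generate the Lie algebra $\mathfrak{sl}(\HH_f)$, whose standard and adjoint representations are irreducible. Schur's lemma finishes the proof.
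\end{proof}

\section{The periods do not determine $X_f$}

\begin{thm}\label{thm:periods}
For every $f\in B$, the set of $f'\in B$ such that $X_{f'}$ and $X_f$ have the same periods is dense in $B$ in the analytic topology. Among these $X_{f'}$ there are infinitely many which are pairwise non-birational.
\end{thm}
\begin{proof}
Choose a lift $\tilde f\in\widetilde B$ of $f$. By Proposition \ref{prop:dense} below, the orbit $\Gamma P(\tilde f)$ is dense in $\BB$. As $P$ is open, the inverse image of this orbit is dense in $\widetilde B$, and so its image $E$ is dense in $B$.

By equivariance, each $f'\in E$ has a lift $\tilde f'$ with $P(\tilde f')=P(\tilde f)$. Parallel transport along a path from $\tilde f$ to $\tilde f'$ is then an isometry $H^n(X_f,\ZZ)\to H^n(X_{f'},\ZZ)$ taking $H^{n,0}(X_f)$ to $H^{n,0}(X_{f'})$.

By Lemma \ref{lem:smooth}, the birational classes in $B$ are the fibres of the morphism from $B$ to the coarse moduli space of smooth hypersurfaces. This morphism is non-constant, since $P$ is. Its fibres are thus proper closed subvarieties of $B$, and finitely many of them cannot cover the dense set $E$.
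\end{proof}

For $n=3$, non-isomorphic quintics are not derived equivalent \cite[Thm.~1.1]{Ou}, so we also get infinitely many derived categories with the same periods.

It remains to prove the following.

\begin{prop}\label{prop:dense}
The group $\Gamma$ is dense in $\PU(1,d-1)$.
\end{prop}

The plan is to identify $\HH$ with a hypergeometric local system, whose monodromy is known not to be discrete. Lemma \ref{lem:irreducible} then leaves no room between non-discrete and dense.

\subsection{The periods are Lauricella functions}
Let $\mu=(\mu_1,\dots,\mu_r)$ be rational numbers in $(0,1)$ with sum 2. Given distinct points $z_1,\dots,z_r\in\PP^1$, let $L$ be the rank 1 local system on their complement with monodromy $e^{2\pi i\mu_k}$ around $z_k$. Then $H^1(L)$ has dimension $r-2$, and the projective spaces $\PP H^1(L)$ form a flat bundle over the space of ordered configurations. Its monodromy is the Deligne--Mostow group $\Gamma_\mu\subset\PU(1,r-3)$, see \cite[\S\S2--3]{DM}.

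We take $r=d+2$, with points $0,\infty,a_1,\dots,a_d$ and weights
\begin{equation}\label{eqn:weights}
\mu=\Big(\frac1{d-1},\frac1{d-1},s,\dots,s\Big),\qquad s=\frac{2(d-2)}{d(d-1)}.
\end{equation}

\begin{lemma}\label{lem:lauricella}
The group $\Gamma$ contains a conjugate of $\Gamma_\mu$.
\end{lemma}
\begin{proof}
Write $f(z)=f(1,z)$, and define smooth affine varieties of dimensions $1$ and $n-1$ by
\begin{align*}
A_f&=\{(z,y,w)\in(\CC^*)^3 : y^{d(d-1)}=f(z),\ w^{d-1}=z\},\\
U&=\{1+u_2^{d-1}+u_3^{d-1}+u_4^d+\dots+u_{d-1}^d=0\}\subset\CC^{d-2}.
\end{align*}
There is a dominant morphism $\pi\colon A_f\times U\to X_f$, given by
\[
(x_0:\dots:x_{d-1})=(1:z:y^du_2:w^{-1}y^du_3:y^{d-1}u_4:\dots:y^{d-1}u_{d-1}).
\]
Under this substitution the equation of $X_f$ becomes $f(z)$ times the equation of $U$. Let $\Omega_f$ and $\omega$ be the residue forms of top degree on $X_f$ and $U$. Since $2d+(d-4)(d-1)-d(d-1)=-2(d-2)$, we find
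\[
\pi^*\Omega_f=\pm\,\eta_f\wedge\omega,\qquad \eta_f=\frac{dz}{w\,y^{2(d-2)}}=z^{-1/(d-1)}f(z)^{-s}\,dz.
\]
The class of $\pi^*\Omega_f$ is non-zero, because this form is non-zero and extends holomorphically to a smooth compactification \cite[Cor.~3.2.13]{Del}.

The curve $A_f$ is an unramified abelian cover of $\PP^1\setminus\{0,\infty,a_1,\dots,a_d\}$, and $\eta_f$ is an eigenform for the covering group. Let $\LL_f\subset H^1(A_f,\CC)$ be the eigenspace containing its class. This is the $d$-dimensional space $H^1(L)$ for the weights \eqref{eqn:weights}, so the projective monodromy of the local system $\LL$ on $B$ contains $\Gamma_\mu$.

The map $\pi$ is defined in families over $B$, and $U$ does not depend on $f$. By Lemma \ref{lem:eigenspace}, $\HH_f$ is spanned by $[\Omega_f]$ and its first derivatives. Hence $\pi^*$ gives a non-zero map of local systems $\HH\to\LL\otimes[\omega]$. Both have rank $d$ and $\HH$ is irreducible, so this map is an isomorphism.
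\end{proof}

\subsection{The monodromy is not discrete}
We need the following consequence of the main theorem of \cite{Mos}, which says that for $r\ge7$ a discrete $\Gamma_\mu$ satisfies the condition $\Sigma$INT.

\begin{thm}[Mostow]\label{thm:mostow}
Suppose that $r\ge7$ and that $\Gamma_\mu$ is discrete in $\PU(1,r-3)$. Then $(1-\mu_k-\mu_l)^{-1}\in\frac12\ZZ$ for all $k\ne l$ with $\mu_k+\mu_l<1$.
\end{thm}

\begin{proof}[Proof of Prop.~\ref{prop:dense}]
For the weights \eqref{eqn:weights} we have $r=d+2\ge7$ and
\[
\Big(1-\frac1{d-1}-s\Big)^{-1}=\frac{d(d-1)}{(d-2)^2}>0.
\]
As $d-1$ is prime to $d-2$, this number lies in $\frac12\ZZ$ only if $(d-2)^2$ divides $2d$. That is false for $d=5$, and for $d\ge6$ we have $(d-2)^2>2d$. By Theorem \ref{thm:mostow} and Lemma \ref{lem:lauricella}, the group $\Gamma$ is not discrete.

The closure of $\Gamma$ therefore has a non-zero Lie algebra. Its complexification is a $\Gamma$-stable subspace of $\mathfrak{sl}(\HH_f)$, and so is all of $\mathfrak{sl}(\HH_f)$ by Lemma \ref{lem:irreducible}. Since $\PU(1,d-1)$ is connected, $\Gamma$ is dense.
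\end{proof}

For $d=4$ the number $d(d-1)/(d-2)^2$ is an integer, so the argument does not apply to quartic surfaces.

\section{The integral Hodge structure does not determine $Y_f$}
From now on $f$ denotes a binary quintic without multiple roots, and the smooth plane quintic $g$ is fixed.

\begin{thm}\label{thm:hodge}
For every $N$ there are quintics $Y_1,\dots,Y_N$ of the form $Y_f$, no two of which are birational or derived equivalent, such that for all $i,j$ the following hold.
\begin{enumerate}
\item For every $m\ge1$ there is an isomorphism of Hodge structures $H^3(Y_i,\ZZ)\cong H^3(Y_j,\ZZ)$ which preserves the intersection form modulo $m$.
\item For every prime $p$ there is an isomorphism of polarised Hodge structures $H^3(Y_i,\ZZ_{(p)})\cong H^3(Y_j,\ZZ_{(p)})$.
\item The quintics $Y_i$ and $Y_j$ have the same periods.
\end{enumerate}
\end{thm}

Here is an outline of the proof. The Hodge structure of $Y_f$ is governed by a line in a Hermitian space of dimension 3 over $\QQ(e^{2\pi i/5})$, and locally every line occurs. We choose lines in such a way that any two of the resulting quintics are related by two rational Hodge isometries with coprime denominators. This gives (2). Strong approximation combines the two isometries into one integral map. Applied to a special linear group it gives (1), and applied to a symplectic group it gives (3).

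\subsection{The cohomology of $Y_f$}
Let $\zeta=e^{2\pi i/5}$, $K=\QQ(\zeta)$ and $\cO=\ZZ[\zeta]$. Consider the curve and the surface
\[
C_f=\{f(x_0,x_1)=y^5\}\subset\PP^2,\qquad S=\{g(x_2,x_3,x_4)=w^5\}\subset\PP^3.
\]
The group $\mu_5$ acts on $Y_f$ and $C_f$ by scaling $(x_0,x_1)$, and on $S$ by scaling $(x_2,x_3,x_4)$. For a rational representation $E$ of $\mu_5$, we write $E=E^{\mu_5}\oplus E'$, where $E'$ is the sum of the non-trivial summands. Put $V=H^1(C_f,\QQ)$ and $W=H^2(S,\QQ)'$. We have $V=V'$, since $C_f/\mu_5=\PP^1$.

\begin{lemma}\label{lem:decomposition}
The Hodge structure $H^3(Y_f,\QQ)^{\mu_5}$ is locally constant in $f$. Its orthogonal complement is
\[
H^3(Y_f,\QQ)'\cong(V\otimes W)^{\mu_5},
\]
as a variation of Hodge structure. On this summand, the intersection form is a constant multiple of the product of the forms on $V$ and $W$.
\end{lemma}
\begin{proof}
The Jacobian ring of $Y_f$ is the tensor product of the Jacobian rings $R(f)$ and $R(g)$, and $R(f)$ lives in degrees $0,\dots,6$. Classes coming from $R(f)_a\otimes R(g)$ have eigenvalue $\zeta^{a+2}$, so the invariant ones have $a=3$. They are killed by multiplication by any binary quintic, which proves the first claim.

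Let $C_f^\circ=\{f=1\}\subset\CC^2$ and $S^\circ=\{g=1\}\subset\CC^3$. The open subset $Y_f^\circ\subset Y_f$ where $f\neq0$ is the quotient of $C_f^\circ\times S^\circ$ by the free diagonal action of $\mu_5$. On its complement $\{f=g=0\}$ the action of $\mu_5$ extends to an action of $\CC^*$, and so is trivial on cohomology. The action on $C_f\setminus C_f^\circ$ and $S\setminus S^\circ$ is trivial. Hence
\[
H^3(Y_f,\QQ)'=H^3_c(Y_f^\circ,\QQ)',\qquad H_c^*(C_f^\circ,\QQ)'=V,\qquad H_c^*(S^\circ,\QQ)'=W.
\]
These identifications respect Hodge structures, cup products and parallel transport. The remaining claims follow from the K\"unneth formula.
\end{proof}

The action of $\mu_5$ makes $V$ a 3-dimensional vector space over $K$. There is a non-degenerate Hermitian form $h$ on $V$, linear in the first variable, such that the intersection form is $\operatorname{Tr}_{K/\QQ}((\zeta-\zeta^{-1})h)$. For a $K$-subspace $E\subset V$, write $E_k\subset E\otimes_\QQ\CC$ for the eigenspace with eigenvalue $\zeta^k$.

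The holomorphic forms on $C_f$ correspond to $y^{2-a}R(f)_a$ for $a=0,1,2$. So $V_k^{1,0}$ has dimension $k-1$ for $1\le k\le4$. In particular $\ell_f=V_2^{1,0}$ is a line, and its orthogonal complement $V_2^{0,1}$ corresponds to the 2-dimensional space $y^2R(f)_5$. Since $H^{3,0}(Y_f)$ has eigenvalue $\zeta^2$, it is the tensor product of $\ell_f$ with a fixed line in $W\otimes\CC$.

Choose a form $f_0$, and a small 2-dimensional polydisc $Z$ of binary quintics through $f_0$ whose tangent space maps isomorphically to $R(f_0)_5$. By parallel transport in $Z$, we identify all the $H^1(C_f,\QQ)$ with one space $V$, and all the $H^3(Y_f,\ZZ)$ with one symplectic lattice $H$.

\begin{lemma}\label{lem:local}
After shrinking $Z$, the map $f\mapsto\ell_f$ is an isomorphism from $Z$ onto an open subset of $\PP(V_2)$, and there is an integer $e$ such that at most $e$ points of $Z$ give quintics in any one Hodge equivalence class.
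\end{lemma}
\begin{proof}
The derivative of $f\mapsto\ell_f$ at $f_0$ is the multiplication map
\[
R(f_0)_5\to\Hom(y^2R(f_0)_0,\,y^2R(f_0)_5),
\]
which is an isomorphism. This gives the first claim. As $H^{3,0}(Y_f)$ determines $\ell_f$, it also shows that $Z$ injects into the period domain of $H$. The group $\Sp(H)$ acts properly discontinuously on that domain. So for small $Z$ we may take $e$ to be the order of the stabiliser of the period point of $Y_{f_0}$.
\end{proof}

For $\gamma\in\GL_K(V)$, let $\rho(\gamma)\in\GL(H\otimes\QQ)$ act as $\gamma\otimes1$ on $(V\otimes W)^{\mu_5}$ and as the identity on the orthogonal complement. Then $\rho$ is a homomorphism, and it takes isometries of $h$ to symplectic maps.

\begin{lemma}\label{lem:hodgemaps}
Let $f,f'\in Z$, and suppose that $\ell_f=(Kv)_2$ and $\ell_{f'}=(Kv')_2$ for vectors $v,v'\in V$. If $\gamma\in\GL_K(V)$ satisfies $\gamma v=v'$ and $\gamma(v^\perp)=v'^\perp$, then $\rho(\gamma)$ is an isomorphism of Hodge structures $H^3(Y_f,\QQ)\to H^3(Y_{f'},\QQ)$.
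\end{lemma}
\begin{proof}
For the curve $C_f$ we have $V_2^{0,1}=(v^\perp)_2$, and by conjugation $V_3^{1,0}=(v^\perp)_3$. Thus
\[
H^{1,0}(C_f)=(Kv)_2\oplus(v^\perp)_3\oplus V_4,
\]
and similarly for $f'$. So $\gamma$ is an isomorphism of Hodge structures $H^1(C_f,\QQ)\to H^1(C_{f'},\QQ)$, and we conclude by Lemma \ref{lem:decomposition}.
\end{proof}

\subsection{Two isometries with coprime denominators}

\begin{prop}\label{prop:vectors}
For every $t$ there are distinct $f_1,\dots,f_t\in Z$, vectors $v_i\in V$ with $\ell_{f_i}=(Kv_i)_2$, and an odd integer $q$, with the following property. For all $i,j$ there are isometries $\alpha,\beta$ of $(V,h)$ of determinant $1$, both taking $v_i$ to $v_j$, such that
\begin{itemize}
\item $\rho(\alpha)\in\Sp(H\otimes\ZZ_{(p)})$ for all $p\nmid q$, and $\rho(\alpha)\equiv1\pmod2$;
\item $\rho(\beta)\in\Sp(H\otimes\ZZ_{(p)})$ for all $p\mid q$.
\end{itemize}
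\end{prop}
\begin{proof}
Since $K$ is dense in $\CC$, the lines $(Kv)_2$ are dense in $\PP(V_2)$. So we can find $e_1\in V$ such that $(Ke_1)_2$ lies in the image of $Z$. By the Hodge--Riemann relations $h(e_1,e_1)\ne0$. Extend $e_1$ to an orthogonal basis $e_1,e_2,e_3$, scaled so that the numbers $c_i=h(e_i,e_i)$ lie in $\cO$. We write endomorphisms of $V$ as matrices in this basis.

The endomorphism $\rho(\gamma)-1$ depends $\QQ$-linearly on $\gamma-1$. Clearing denominators, we find a positive integer $M$ such that, for every prime $p$,
\begin{equation}\label{eqn:integrality}
\gamma-1\in M\cdot\Mat_3(\cO\otimes\ZZ_{(p)})\ \Longrightarrow\ \rho(\gamma)-1\in2\End(H\otimes\ZZ_{(p)}).
\end{equation}
We may assume that $M$ is divisible by $6$ and by $c_2$. Put
\[
b=1+M\zeta,\qquad u=b/\bar b,\qquad q=N_{K/\QQ}(b).
\]
Then $q>1$, $q\equiv1\pmod M$, $qu\in\cO$ and $u\bar u=1$. For $p\nmid q$, the element $u$ is a unit of $\cO\otimes\ZZ_{(p)}$ which is congruent to 1 modulo $M$. The ten roots of unity in $K$ are distinct modulo 3, and $u\ne1$, so $u$ has infinite order.

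For an integer $k\ge t$ and $1\le i\le t$, define
\[
\lambda_i=q^ku^i\in\cO,\qquad v_i=\lambda_ie_1+e_2,\qquad w_i=c_2e_1-c_1\bar\lambda_ie_2.
\]
The lines $(Kv_i)_2$ are distinct, and they tend to $(Ke_1)_2$ as $k\to\infty$. We fix $k$ so large that they are of the form $\ell_{f_i}$ with $f_i\in Z$.

Let $\alpha=\diag(u^{j-i},1,u^{i-j})$. This is an isometry of determinant 1 taking $v_i$ to $v_j$. Applying \eqref{eqn:integrality} to $\alpha$ and $\alpha^{-1}$ gives the first property.

Put $c=c_1q^{2k}+c_2$. The vectors $v_i,w_i,e_3$ are orthogonal, with
\[
h(v_i,v_i)=c,\qquad h(w_i,w_i)=c_1c_2c,\qquad \det(v_i,w_i,e_3)=-c.
\]
These numbers are non-zero and independent of $i$. So the map $\beta$ taking $(v_i,w_i,e_3)$ to $(v_j,w_j,e_3)$ is an isometry of determinant 1, and both $\beta$ and $\beta^{-1}$ have entries in $c^{-1}\cO$. Suppose that $p\mid q$. Then $M$ is a unit of $\cO\otimes\ZZ_{(p)}$. Hence so is its divisor $c_2$, and so is $c$, as $c\equiv c_2\pmod p$. Applying \eqref{eqn:integrality} to $\beta$ and $\beta^{-1}$ gives the second property.
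\end{proof}

\subsection{Passing from $\ZZ_{(p)}$ to $\ZZ$}
Let $\widehat\QQ=\widehat\ZZ\otimes\QQ$ be the ring of finite ad\`eles. We use two known results.

The first is strong approximation \cite[Thm.~7.12]{PR}: the group $\SL_2(K)$ is dense in $\SL_2(K\otimes\widehat\QQ)$, and $\Sp_{2r}(\QQ)$ is dense in $\Sp_{2r}(\widehat\QQ)$.

The second is Beauville's theorem \cite{Bea} that the monodromy group of the family of all smooth quintic 3-folds is the stabiliser in $\Sp(H)$ of a quadratic form on $H/2H$. In particular, every element of $\Sp(H)$ which is congruent to 1 modulo 2 is induced by parallel transport.

\begin{proof}[Proof of Thm.~\ref{thm:hodge}]
Apply Proposition \ref{prop:vectors} with $t=eN$. By Lemma \ref{lem:local}, after renumbering we may assume that no two of the quintics $Y_i=Y_{f_i}$, $1\le i\le N$, are Hodge equivalent. By \cite[Prop.~2.1]{OR} they are pairwise not derived equivalent. They are pairwise non-isomorphic, and hence non-birational by the argument of Lemma \ref{lem:smooth}.

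Fix $i$ and $j$, and let $\alpha,\beta$ be as in Proposition \ref{prop:vectors}. Put $\gamma_p=\alpha$ if $p\nmid q$, and $\gamma_p=\beta$ if $p\mid q$. By Lemma \ref{lem:hodgemaps}, the map $\rho(\gamma_p)$ is an isomorphism as required in (2). The $\gamma_p$ together define an ad\`elic transformation $\hat\gamma$ of $V$, which satisfies
\[
\rho(\hat\gamma)\in\Sp(H\otimes\widehat\ZZ),\qquad\rho(\hat\gamma)\equiv1\pmod2.
\]

\emph{Proof of (1):} The map $\beta^{-1}\hat\gamma$ fixes $v_i$, preserves $v_i^\perp$ and has determinant 1. So it is an ad\`elic point of the group $\SL(v_i^\perp)\cong\SL_2$ over $K$. By strong approximation, $\hat\gamma$ is a limit of elements $\gamma\in\beta\cdot\SL(v_i^\perp)$ which are defined over $K$. For each of these, $\rho(\gamma)$ is an isomorphism of rational Hodge structures, by Lemma \ref{lem:hodgemaps}.

If $\gamma$ is close enough to $\hat\gamma$, then $\rho(\gamma)$ lies in $\GL(H\otimes\widehat\ZZ)$ and is congruent to $\rho(\hat\gamma)$ modulo $m$. Being rational, it then lies in $\GL(H)$, and it preserves the intersection form modulo $m$.

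\emph{Proof of (3):} Let $T=(Kv_i\otimes W)^{\mu_5}\subset H\otimes\QQ$. The intersection form is non-degenerate on $T$, and $T\otimes\CC$ contains $H^{3,0}(Y_i)$. The maps $\rho(\alpha)$ and $\rho(\beta)$ agree on $T$, so $\rho(\beta)^{-1}\rho(\hat\gamma)$ is an ad\`elic point of $\Sp(T^\perp)$.

By strong approximation, there is a rational symplectic map $\phi$ which agrees with $\rho(\beta)$ on $T$ and is as close as we like to $\rho(\hat\gamma)$. We may thus assume that $\phi\in\Sp(H)$ and $\phi\equiv1\pmod2$. By Beauville's theorem, $\phi\colon H^3(Y_i,\ZZ)\to H^3(Y_j,\ZZ)$ is induced by parallel transport. Finally,
\[
\phi(H^{3,0}(Y_i))=\rho(\beta)(H^{3,0}(Y_i))=H^{3,0}(Y_j).\qedhere
\]
\end{proof}

\section{Further questions}
The proof of Theorem \ref{thm:hodge} shows where the polarised problem differs from the two we have treated. To obtain a Hodge equivalence in the same way, we would have to approximate $\beta^{-1}\hat\gamma$ in the special unitary group of $v_i^\perp$. That group is compact at both real places of $\QQ(\sqrt5)$, so strong approximation fails for it. In Theorem \ref{thm:periods} the corresponding obstruction is that the monodromy acts properly discontinuously on the full period domain, although its orbits in $\BB$ are dense.

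We end with three questions.
\begin{itemize}
\item Can two non-isomorphic smooth quintic 3-folds be Hodge equivalent?
\item Are the quintics which have the same periods as some non-isomorphic quintic Zariski dense in the moduli space? Equivalently, does every non-empty Zariski open set contain one?
\item Does Theorem \ref{thm:hodge}(1) hold for Calabi--Yau hypersurfaces of every dimension $n\ge3$? Our proof uses that the Hodge structure of $C_f$ is determined by a single line, which is special to degree 5.
\end{itemize}

\end{document}
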